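\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\head}[1]{\medskip\noindent{\bf #1 }}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Coarse differentiation and regular maps of a class of solvable Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Peng showed that a quasi-isometry between non-degenerate, unimodular, split abelian-by-abelian Lie groups is close to standard maps on most of a large box. We prove this for all regular maps, hence for all coarse embeddings, with no assumption on unimodularity, rank or dimension. When the ranks agree and the roots of the domain positively span, we find the exact condition on the two sets of roots which forces every regular map to be at bounded distance from a single standard map. Under this condition every coarse embedding is a quasi-isometric embedding.
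\end{abstract}

\tableofcontents

\section{Introduction}

A map $\phi$ between metric spaces is \emph{$K$-regular} if
\[ d(\phi(p),\phi(q))\le K d(p,q)+K \]
and the preimage of each unit ball can be covered by $K$ unit balls; compare \cite{BST}. A \emph{coarse embedding} is a map with such an upper bound for which $d(\phi(p),\phi(q))\to\infty$ uniformly as $d(p,q)\to\infty$. Between connected Lie groups, quasi-isometric embeddings are coarse embeddings, and coarse embeddings are regular. A regular map may identify points that are arbitrarily far apart.

We study regular maps between non-degenerate, split abelian-by-abelian Lie groups $G=\HH\rtimes\A$ and $G'=\HH'\rtimes\A'$ (see Section \ref{geometry}). Eskin, Fisher and Whyte \cite{EFW1,EFW2} introduced coarse differentiation to describe the quasi-isometries of the simplest such unimodular group, Sol. Peng \cite[Theorem 1.1]{P1} proved that a quasi-isometry between unimodular groups of this class is sublinearly close to a standard map on most of the points of most of the tiles of a large box. In \cite{P2} she showed that it is at bounded distance from one standard map. The recent preprint \cite{OA} shows that self quasi-isometries of all unimodular real-triangulable groups act affinely on heights, up to bounded error.

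These results concern quasi-isometries. For symmetric spaces, Fisher and Whyte \cite{FW} proved rigidity theorems for quasi-isometric embeddings in equal rank, and Bensaid \cite{Be} proved that rank is monotone under coarse embeddings if the domain has no Euclidean factor. The Poincar\'e profiles, which are the usual obstructions to regular maps, are the same for all unimodular groups in our class \cite{HMT}.

Write $\triangle,\triangle'$ for the sets of roots, normalized to have unit length. A linear map $L:\A\to\A'$ is \emph{admissible} if every $\alpha\in\triangle$ is a positive multiple of $\beta\circ L$ for some $\beta\in\triangle'$. A \emph{standard map} is a product $g\times f$, where $f$ is affine with admissible linear part and $g$ respects the root spaces accordingly (Definition \ref{standard}). Our first result extends Peng's local theorem to regular maps.

\begin{theorem}\label{local}
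Let $G,G'$ be non-degenerate, split abelian-by-abelian Lie groups. Given $K$ and $\epsilon>0$, there are $\ell_0,\varrho_0>0$ with the following property. If $\phi:G\to G'$ is $K$-regular and $\Omega\subset\A$ is a cube of side at least $\ell_0$, then there is a scale $\varrho=2^{-j}\in[\varrho_0,\epsilon]$ such that every tiling
\[ \BB(\Omega)=\bigsqcup_{i\in\mathbf I}\BB_i\sqcup\Upsilon \]
by copies of $\BB(\varrho\Omega)$ has a subset $\mathbf I_0\subset\mathbf I$ satisfying:
\begin{enumerate}
\item the tiles outside $\mathbf I_0$ have total measure at most $\epsilon|\BB(\Omega)|$;
\item for $i\in\mathbf I_0$, the map $\phi$ is within $\epsilon\diam(\varrho\Omega)$ of a standard map on a subset of $\BB_i$ of relative measure at least $1-\epsilon$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{monotone}
If there is a regular map $G\to G'$, then there is an admissible map $\A\to\A'$. In particular $\dim\A\le\dim\A'$ and $|\triangle|\le|\triangle'|$.
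\end{corollary}

For a quasi-isometry the corollary applies in both directions. Admissible maps then match the roots bijectively, and we recover the conclusion of \cite[Theorem 1.1]{P1}.

Our main result says when the tiles, the exceptional sets and the growing error can all be removed. We say that $\triangle$ \emph{positively spans} if $\sum w_\alpha\alpha=0$ for some numbers $w_\alpha>0$. This holds when $G$ is unimodular. A \emph{bend} is a pair of admissible maps $L,L'$ with
\[ L't=L(t+\alpha(t)v), \]
where $v\in\A$, and $\alpha$ is the one and only root of $G$ that is positive at $v$. The existence of a bend depends only on $\triangle$ and $\triangle'$.

\begin{theorem}\label{global}
Let $G,G'$ be non-degenerate, split abelian-by-abelian Lie groups of equal rank, and suppose that $\triangle$ positively spans.
\begin{enumerate}
\item If there is no bend, then every $K$-regular map $G\to G'$ is within distance $C(G,G',K)$ of a standard map, and every coarse embedding $G\to G'$ is a quasi-isometric embedding.
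\item If there is a bend, then there are a group $G''$ with root set $\triangle'$ and a quasi-isometric embedding $G\to G''$ at infinite distance from every standard map.
\end{enumerate}
\end{theorem}

We say that $G$ has \emph{no rank one factor} if, for each root $\alpha$, the roots other than $\pm\alpha$ span $\A^*$.

\begin{corollary}\label{cases}
For $G,G'$ as in Theorem \ref{global}, the conclusions of (i) hold in each of the following cases:
\begin{itemize}
\item[(a)] every open half-space of $\A^*$ bounded by a hyperplane through $0$ contains at least two roots of $G$;
\item[(b)] $G$ has no rank one factor, and $G'$ has no more root kernels than $G$;
\item[(c)] $G$ has no rank one factor, and no three pairwise non-parallel roots of $G'$ are linearly dependent.
\end{itemize}
\end{corollary}

Case (a) allows every target of the same rank, and case (b) includes $G'=G$. The dimensions and Jordan forms of the root spaces are arbitrary throughout.

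When a bend exists we obtain only Theorem \ref{local}. We do not decide whether, in the presence of a bend but with no rank one factor, regular maps are close to products $g\times f$ with non-affine $f$. Also, a rank one factor produces a bend as soon as there is an admissible map, so Theorem \ref{global} does not contain the results of \cite{EFW2,P2} for such groups.

\subsection{Proof outline}
Regularity is used only through a count: exponentially many separated points cannot be sent into a small ball. Theorem \ref{local} follows by combining this count with quantitative differentiation of the $\A'$ coordinate of $\phi$ along flats.

For Theorem \ref{global}, the count shows that the rescaled $\A'$ coordinate on a random flat converges to a Lipschitz map whose sublevel sets are constrained. We call such maps barrier maps. Section \ref{sec-barrier}, the core of the paper, shows that they are affine. There we start at a point where the derivative is nearly maximal, show that the map is exactly affine nearby, and enlarge the affine region by a degree argument. Section \ref{sec-random} passes from random flats to all points, and Section \ref{sec-global} makes the error bounded.

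The use of boxes, and the passage from sublinear to bounded error through boundary maps, go back to \cite{EFW1,EFW2,P1,P2}. Limits of heights on sampled flats, constrained by counting endpoints, are used for quasi-isometries in \cite{OA}. The iteration in Lemma \ref{regularity} follows a familiar scheme from elliptic regularity theory. None of the rigidity theorems quoted above is used in the proofs.

\section{Preliminaries}

\subsection{Geometry of the groups}\label{geometry}
We take the normal form of \cite[Section 2.1]{P1} as our definition, grouping roots that are positive multiples of each other. Thus $\A=\R^k$ is Euclidean, $k$ is the \emph{rank}, and $\triangle$ is a finite set of unit functionals spanning $\A^*$. An element $t\in\A$ acts on $\HH=\bigoplus_{\alpha\in\triangle}V_\alpha$ by $\exp(\alpha(t)J_\alpha)$ on $V_\alpha\neq0$, where $J_\alpha$ has positive real eigenvalues. The group law is $(x,t)(y,s)=(x+t\cdot y,t+s)$. We use the left invariant metric
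\[ |dt|^2+\sum_\alpha|\exp(-\alpha(t)J_\alpha)dx_\alpha|^2 \]
and the measure $dx\,dt$, which is a Haar measure if $G$ is unimodular. The sets $\{x\}\times\A$ are \emph{flats}. We put $\pi(x,t)=t$, and write $n_\alpha$ for the unit vector dual to $\alpha$.

Choose a basis of $V_\alpha$ in which $J_\alpha$ is triangular with small off-diagonal entries. Then $\exp(rJ_\alpha)$ expands the sup norm at an exponential rate for $r>0$. Put
\[ U_\alpha(r)=\exp(rJ_\alpha)[-1,1]^{\dim V_\alpha},\qquad \nu_\alpha(v)=\inf\{r: v\in U_\alpha(r)\}. \]
The expansion gives
\begin{equation}\label{sum}
\nu_\alpha(v_1+\dots+v_n)\le\max_i\nu_\alpha(v_i)+C\log n .
\end{equation}
Up to multiplicative and additive constants,
\begin{equation}\label{distance}
d((x,t),(y,s))\asymp|t-s|+\sum_\alpha\big(\nu_\alpha(x_\alpha-y_\alpha)-\alpha(t)\big)^+ .
\end{equation}
For the upper bound, change each $x_\alpha$ in turn after travelling along $n_\alpha$. For the lower bound, apply (\ref{sum}) to the unit steps of a geodesic.

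\subsection{Notations}
For a cube $Q\subset\A$ let $X(Q)=\prod_\alpha U_\alpha(\max\alpha(Q))$. The \emph{box} of $Q$ is $\BB(Q)=X(Q)\times Q$. A \emph{tiling} of $\BB(\Omega)$ at scale $\varrho=2^{-j}$ is a family of subsets $(y+X(Q))\times Q$ of $\BB(\Omega)$, disjoint up to null sets, where each $Q$ is a dyadic subcube of $\Omega$ of generation $j$. These subsets are left translates of $\BB(\varrho\Omega)$, and $\Upsilon$ denotes the part they leave uncovered. If $Q$ is large and does not meet $\partial\Omega$, lattice translates of $X(Q)$ fill nearly all of $X(\Omega)$. So for large $\Omega$ there are tilings with $|\Upsilon|\le C\varrho|\BB(\Omega)|$.

\begin{definition}\label{standard}
A map $(x,t)\mapsto(g(x),f(t))$ is \emph{standard} if $f$ is affine with admissible linear part $L$ and the components $g_\beta$, $\beta\in\triangle'$, satisfy the following. If $\beta L$ is a positive multiple of $\alpha\in\triangle$, then $g_\beta$ depends only on $x_\alpha$. If there is no such $\alpha$, then $g_\beta$ is constant.
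\end{definition}

An admissible $L$ is injective. In equal rank it is invertible, and for each $\alpha$ there is exactly one $\beta=\sigma_L(\alpha)$ with $\beta L\in\R_{>0}\alpha$. We call $\sigma_L$ the \emph{type} of $L$.

A root $\alpha$ is \emph{extreme} if it is the only root positive at some vector. By Farkas' lemma, this means that $\alpha$ is not a non-negative combination of the other roots.

The letter $C$ denotes constants depending only on $G,G',K$, and in Section \ref{sec-barrier} on the data fixed there.

\subsection{Two estimates for regular maps}
Write a $K$-regular map as $\phi=(u,\tau)$, with $u=(u_\beta)_{\beta\in\triangle'}$ and $\tau:G\to\A'$. Restrict $\phi$ to a net, extend $u$ using nearest net points, and extend $\tau$ as a Lipschitz map. This moves $\phi$ a bounded distance. So, after increasing $K$, we assume throughout that $\phi$ is Borel and $\tau$ is $K$-Lipschitz.

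\begin{lemma}\label{path}
If $p,q$ are joined by a path of length at most $\ell$ on which $\beta\tau\le h$, then $\nu_\beta(u_\beta(p)-u_\beta(q))\le h+C\log(\ell+2)$.
\end{lemma}
\begin{proof}
Each unit step changes $u_\beta$ by an element of $U_\beta(h+C)$. Apply (\ref{sum}).
\end{proof}

\begin{lemma}\label{count}
Let $v$ be uniformly distributed in $U_\alpha(r)$, where $r\ge\alpha(t)$. The probability that $\phi(x+v,t)$ lies in a given ball of radius $R$ is at most $\exp\big(C(R+1)-(r-\alpha(t))/C\big)$.
\end{lemma}
\begin{proof}
The ball, and hence its preimage, is covered by $e^{C(R+1)}$ unit balls. The $v$ for which $(x+v,t)$ lies in a given unit ball belong to a translate of $U_\alpha(\alpha(t)+C)$. Finally, the volume of $U_\alpha(r)$ is proportional to $e^{r\operatorname{tr}J_\alpha}$.
\end{proof}

\section{Inside of a box}
In this section we prove Theorem \ref{local}. We use the following standard consequence of Dorronsoro's theorem \cite{Do}. Let $F:\A\to\A'$ be $K$-Lipschitz, $M\ge1$ and $\epsilon>0$. Call a cube $Q$ with centre $t_Q$ \emph{bad} if $F$ is not within $\epsilon\diam Q$ of an affine map on $B(t_Q,M\diam Q)$. Then the volumes of the bad dyadic subcubes of a cube $\Omega$ sum to at most $N|\Omega|$, where $N$ depends only on $K,M,\epsilon$ and the dimensions.

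\begin{proof}[Proof of Theorem \ref{local}]
It suffices to obtain (i) and (ii) with $C\epsilon$ in place of $\epsilon$, for small $\epsilon$.

\head{The scale.} For each linear $L:\A\to\A'$ choose $M(L)\ge4$ with the following property: whenever $\beta L\notin\R_{>0}\gamma$, with $\beta\in\triangle'$ and $\gamma\in\triangle$, there is $z\in\A$ with
\begin{equation}\label{escape}
\gamma(z)=1,\qquad\beta Lz\le0,\qquad|z|\le M(L)-1.
\end{equation}
Cover the linear maps of norm at most $K+1$ by finitely many balls with centres $L_i$ and radii $\epsilon/M(L_i)$. Let $M=\max M(L_i)$.

Apply Dorronsoro's theorem to each $\tau(x,\cdot)$ and integrate over $x\in X(\Omega)$. Among any $\lceil N\epsilon^{-2}\rceil$ generations there is one in which at most $\epsilon^2$ of the pairs $(x,Q)$ are bad. This gives $\varrho\in[\varrho_0,\epsilon]$. Let $\mathbf I_0$ consist of the tiles in which at most $\epsilon$ of the flats are bad. Then (i) holds.

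\head{The map $f$.} Fix a tile $X\times Q$ in $\mathbf I_0$. Put $\ell=\diam Q$, which we may assume is large compared with $M$ and $1/\epsilon$. A \emph{hybrid} of $x,x^0\in X$ takes each root coordinate from one of the two. By Fubini's theorem we can fix $x^0$ so that, for $x$ in a set $X_0$ of relative measure at least $1-2^{|\triangle|}\epsilon$, no hybrid of $x$ and $x^0$ is bad.

Two flats of the tile that differ only in the coordinate $\gamma$ are at bounded distance over $\{\gamma\ge\max\gamma(Q)\}$. This half-space contains a ball of radius $M\ell/4$ inside $B(t_Q,M\ell)$. So if neither flat is bad, their affine approximations differ by at most $C\epsilon\ell$ on $B(t_Q,M\ell)$.

Take the affine approximation for $x^0$, keep its value at $t_Q$, and replace its linear part by the centre $L=L_i$ of a ball containing it. Call the result $f$. For every hybrid $y$ of $x\in X_0$ and $x^0$,
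\[ |\tau(y,\cdot)-f|\le C\epsilon\ell\quad\text{on }B(t_Q,M(L)\ell). \]

\head{The map $g$.} For $\beta\in\triangle'$ let $t_\beta$ minimize $\beta f$ on $Q$. Let $x^\beta$ be the hybrid which takes the coordinate $\alpha$ from $x$ if $\beta L\in\R_{>0}\alpha$, and all other coordinates from $x^0$. Put $g_\beta(x)=u_\beta(x^\beta,t_\beta)$.

Join $(x,t)\in X_0\times Q$ to $(x^\beta,t_\beta)$ as follows. Go straight to $t_\beta$. For each coordinate $\gamma$ to be changed, go to $t_\beta+\ell z$ with $z$ as in (\ref{escape}), change the coordinate there, and return. This path has length $O(M\ell)$, and $\beta\tau\le\beta f(t)+C\epsilon\ell$ along it. Lemma \ref{path} and (\ref{distance}) give
\[ d\big(\phi(x,t),(g(x),f(t))\big)\le C\epsilon\ell\qquad\text{on }X_0\times Q. \]

If $L$ were not admissible, $g$ would be independent of some $x_\alpha$. For a suitable choice of the other coordinates, half of the values of $x_\alpha$ would put $\phi(x,t_Q)$ in one ball of radius $C\epsilon\ell$. Since $\max\alpha(Q)-\alpha(t_Q)\ge\ell/C$, this contradicts Lemma \ref{count}.
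\end{proof}

Corollary \ref{monotone} follows by taking a tiling with small $\Upsilon$.

\section{Barrier maps}\label{sec-barrier}
From here to the end of Section \ref{sec-bounded} we assume the hypotheses of Theorem \ref{global}(i). By Corollary \ref{monotone} we may also assume that an admissible map $L$ exists.

It follows that \emph{$G$ has no rank one factor}. Indeed, if all roots other than $\pm\alpha$ vanished at some $v$ with $\alpha(v)>0$, then $L$ and $t\mapsto L(t+\alpha(t)v)$ would form a bend. Hence for each $\alpha$ there is an independent set $S_\alpha\subset\triangle\setminus\{\pm\alpha\}$, with at least two elements, such that
\begin{equation}\label{circuit}
\alpha=\sum_{\gamma\in S_\alpha}b_\gamma\gamma,\qquad \sigma(\alpha)=\sum_{\gamma\in S_\alpha}b'_\gamma\sigma(\gamma),\qquad b_\gamma,b'_\gamma\ne0 .
\end{equation}
The second relation holds for each type $\sigma$, with $b'_\gamma$ depending on $\sigma$.

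Fix $c>0$. A $K$-Lipschitz map $F$ from an open convex subset of $\A$ to $\A'$ satisfies the \emph{barrier condition for $\alpha$} if, for each $t$ in its domain and each $\delta>0$, there is $\beta\in\triangle'$ such that
\[ \text{every path from $t$ to $\{\alpha\ge\alpha(t)+\delta\}$ meets $\{\beta F\ge\beta F(t)+c\delta\}$.} \]
Paths are taken in the domain. We call $F$ a \emph{barrier map} if this holds for all $\alpha\in\triangle$. The condition is preserved by restriction, translation, rescaling $F\mapsto F(\rho\,\cdot)/\rho$, and locally uniform limits. This section is devoted to the following theorem.

\begin{theorem}\label{affine}
Every barrier map is affine.
\end{theorem}

\subsection{Some facts about barrier maps}
Let $\LL$ be the set of admissible $L$ of norm at most $K$ with $\sigma_L(\alpha)L\in[c,\infty)\alpha$ for all $\alpha$. It is compact, and the type is locally constant on it.

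\begin{lemma}\label{derivative}
If a barrier map $F$ is differentiable at $t$, then $L=DF(t)\in\LL$. If $\beta=\sigma_L(\alpha)$, every path from $t$ on which $\beta F\le\beta F(t)$ stays in $\{\alpha\le\alpha(t)\}$.
\end{lemma}
\begin{proof}
Given $\alpha$, one $\beta$ serves for a sequence $\delta_n\to0$. Applying the condition to segments shows that $\beta Lz\ge c$ whenever $\alpha(z)=1$. So $\beta L\in[c,\infty)\alpha$. The second assertion follows by letting $n\to\infty$ in the condition.
\end{proof}

We say that $F$ is \emph{linear along} a subspace $W$ if its domain is $W$-invariant and $F(t+w)=F(t)+Tw$ for a linear map $T:W\to\A'$.

\begin{lemma}\label{along}
Let a barrier map $F$ be linear along $W$ and differentiable at $t$. For $t'$ in its domain put
\[ z=DF(t)^{-1}(F(t')-F(t))-(t'-t). \]
Then $\alpha(z)\ge0$ for every root $\alpha$ with $\alpha|_W\ne0$. In particular, $z\in W$ implies $z=0$.
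\end{lemma}
\begin{proof}
Let $\beta=\sigma_{DF(t)}(\alpha)$, so that $\beta T\ne0$. Moving $t'$ along $W$ does not change $z$, so assume $\beta F(t')=\beta F(t)$. Join $t$ to $t'$ by going far along $W$ in a direction that decreases $\beta F$, crossing over, and coming back. Lemma \ref{derivative} gives $\alpha(z)=\alpha(t)-\alpha(t')\ge0$. If $z\in W$, then all roots are non-negative at $z$, and positive spanning gives $z=0$.
\end{proof}

\begin{lemma}\label{twopieces}
If a barrier map agrees near $0$ with linear maps $L$ on $\{\lambda\le0\}$ and $L'$ on $\{\lambda\ge0\}$, where $0\ne\lambda\in\A^*$, then $L=L'$.
\end{lemma}
\begin{proof}
After rescaling and passing to the limit, the map is defined on $\A$ and is linear along $\ker\lambda$. Write $L't=L(t+\lambda(t)v)$ and suppose $v\ne0$. Then $Lt=L'(t-\lambda(t)v')$ with $v'=v/(1+\lambda(v))$. Lemma \ref{along}, applied on each side, gives $\gamma(v)\ge0$ and $\gamma(v')\ge0$ for all roots $\gamma$ not parallel to $\lambda$. These roots span, so $v'$ is a positive multiple of $v$.

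Some root $\alpha$ is negative at $v$. It is parallel to $\lambda$, and it is the only root positive at $-v$. If $\lambda$ is a negative multiple of $\alpha$, then $(L,L')$ is a bend. Otherwise $(L',L)$ is a bend.
\end{proof}

\subsection{Nearly maximal derivatives}
We prove Theorem \ref{affine} for maps linear along $W$, by downward induction on $\dim W$. The case $W=\A$ is trivial, and the case $W=0$ is the theorem. So fix $W\ne\A$ and $T$, and assume the result for larger subspaces. For the rest of this section, $F$ denotes a barrier map that is linear along $W$ with this $T$.

Put $|y|_*=\operatorname{dist}(y,TW)$ for $y\in\A'$, and let $\langle\cdot,\cdot\rangle_*$ be the associated bilinear form. Since $\sum w_\alpha\alpha=0$, the function
\[ \|t\|=\sum_\alpha w_\alpha\,\alpha(t)^+=\tfrac12\sum_\alpha w_\alpha|\alpha(t)| \]
is a norm on $\A$. Let $\mathcal V$ be the set of vertices of its unit ball. For $L\in\LL$ extending $T$ put $\Lambda(L)=\max_{e\in\mathcal V}|Le|_*^2$. A vertex attaining the maximum is \emph{maximal for $L$}. It does not lie in $W$.

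\begin{lemma}\label{induction}
If $F$ is defined on $\A$, $e\notin W$, and $\partial_eF$ is almost everywhere constant modulo $TW$, then $F$ is affine.
\end{lemma}
\begin{proof}
At a point $t$ of differentiability, $F(t+se)-F(t)-sDF(t)e$ lies in $TW$ for all $s$. By Lemma \ref{along} it vanishes. Since $F$ is Lipschitz, $DF(t)e$ is independent of $t$. So $F$ is linear along $W+\R e$, and the induction hypothesis applies.
\end{proof}

\begin{lemma}\label{regularity}
There is $\epsilon>0$ with the following property. Let $e\in\mathcal V\setminus W$, and let $f$ be affine with linear part $L\in\LL$. Suppose that on the unit ball $|F-f|\le\epsilon$ and $|\partial_eF|_*^2\le|Le|_*^2+\epsilon$ almost everywhere. Then $F$ is affine near $0$.
\end{lemma}
\begin{proof}
Write $B_r=B(0,r)$, $E=F-f$, $h_\alpha=\sigma_L(\alpha)F$, and $a=|\{E\ne0\}\cap B_1|$. Since $DE=0$ almost everywhere on $\{E=0\}$, we have almost everywhere
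\[ |\partial_eE|_*^2\le\epsilon\mathbf 1_{\{E\ne0\}}-2\langle Le,\partial_eE\rangle_* . \]
Multiply by a cutoff function and integrate by parts to get
\begin{equation}\label{energy}
\int_{B_{1/2}}|\partial_eE|_*^2\le\Big(\epsilon+C\sup_{B_{3/4}}|E|\Big)a .
\end{equation}
Call $t\in B_{1/4}$ \emph{good} if $F$ is differentiable at $t$ and the average of $|\partial_eE|_*^2$ over $B(t,\rho)$ is at most $\theta$ for all $\rho\le1/4$. The constant $\theta$ is fixed in Step 1. By the maximal inequality, the other points of $B_{1/4}$ have measure at most $C/\theta$ times the right side of (\ref{energy}).

\head{Step 1.} \emph{If $\sup_{B_{3/4}}|E|$ is small, there are monotone functions $m_\alpha$ with $h_\alpha(t)=m_\alpha(\alpha(t))$ at almost all good points.}

Fix $\eta$ small compared with $c$ and with the distances between elements of $\LL$ of different types. There are $\theta>0$ and $0<\rho_0\le1/4$ such that, for good $t$ and $\rho\le\rho_0$, the map $F$ is within $\eta\rho$ on $B(t,\rho)$ of an affine map with linear part $L_\rho\in\LL$. Otherwise, rescaled counterexamples with $\theta,\rho\to0$ would subconverge to a map contradicting Lemma \ref{induction}.

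Comparing nearby scales shows that the type of $L_\rho$ is independent of $\rho$. At $\rho=\rho_0$ it is $\sigma_L$, because $E$ is small. Hence $DF(t)$ has type $\sigma_L$, and
\[ h_\alpha(t-\rho n_\alpha)\le h_\alpha(t)-c\rho/2\qquad(0\le\rho\le\rho_0). \]
Let $t,t'$ be good, with $h_\alpha(t')\le h_\alpha(t)$. As $E$ is small, $h_\alpha\le h_\alpha(t)$ on the polygonal path with vertices $t$, $t-\rho_0n_\alpha$, $t'-\rho_0n_\alpha$, $t'$. Lemma \ref{derivative} gives $\alpha(t')\le\alpha(t)$. So $h_\alpha$ increases strictly with $\alpha$ on the good set. It is therefore constant on the good part of all but countably many level sets of $\alpha$.

\head{Step 2.} \emph{We may assume that $a$ is as small as we wish.}

In this step ``nearly all'' refers to a ball or interval about $0$ of size depending only on $\triangle$. It allows an exceptional set whose measure tends to $0$ with $\epsilon$, uniformly in $F$ and in the parameter $s$ below. By (\ref{energy}), nearly all points are good.

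Given $\alpha$, pick $\gamma\in S_\alpha$ and $z$ with $\alpha(z)=1$ on which the other members of $S_\alpha$ vanish. For each small $s$ and nearly all $t$, Step 1 and (\ref{circuit}) give
\[ m_\alpha(\alpha(t)+s)-m_\alpha(\alpha(t))=b'_\gamma\big(m_\gamma(\gamma(t)+s\gamma(z))-m_\gamma(\gamma(t))\big). \]
The functionals $\alpha,\gamma$ are independent. Fixing a suitable value of $\gamma(t)$, we find a number $q(s)$ with $m_\alpha(r+s)-m_\alpha(r)=q(s)$ for nearly all $r$. Then $q(s+s')=q(s)+q(s')$ for small $s,s'$, and $|q(s)|\le C|s|$. So $q$ is linear near $0$. By Fubini's theorem, $m_\alpha$ agrees with an affine function at nearly all points.

Thus $F$ agrees with one affine map at nearly all points. Its linear part is a derivative of $F$, and its distance from $f$ on $B_1$ tends to $0$ with $\epsilon$. Replace $f$ by this map and rescale the smaller ball to $B_1$. Now both $a$ and the new $\epsilon$ are small.

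\head{Step 3.} \emph{Iteration.} Since $E$ is Lipschitz, $\sup_{B_{3/4}}|E|\le Ca^{1/k}$. So the points of $B_{1/4}$ that are not good have measure at most $C(\epsilon+a^{1/k})a$.

By Step 1, $\sigma_L(\alpha)E(t)$ is a function of $\alpha(t)$ at almost all good points. Let $N_\alpha\subset[-1/8,1/8]$ be the set where this function is non-zero. Almost every point of $B_{1/4}\cap\alpha^{-1}(N_\alpha)$ either is not good or has $E\ne0$. Hence $|N_\alpha|\le Ca$.

As $G$ has no rank one factor, $E(t)\ne0$ implies $\sigma_L(\alpha)E(t)\ne0$ for two non-parallel roots $\alpha$. Therefore
\[ |\{E\ne0\}\cap B_{1/8}|\le C(\epsilon+a^{1/k})a+Ca^2\le 8^{-k}a/2 . \]
Rescale $B_{1/8}$ to $B_1$, rescaling $f$ in the same way, and repeat. The density of $\{E\ne0\}$ is at least halved each time, so $E(0)=0$. The same iteration can be started on $B(t,1/2)$ for any $t$ near $0$. Thus $E=0$ near $0$.
\end{proof}

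\subsection{Crossing a hyperplane}
We recall the degree formula \cite[Chapter 5]{FG}. If $\Phi:\R^k\to\R^k$ is Lipschitz and $B$ is a ball, then for almost every $y\notin\Phi(\partial B)$ the degree $\deg(\Phi,B,y)$ is the sum of the signs of $\det D\Phi$ over $\Phi^{-1}(y)\cap B$.

\begin{lemma}\label{halfspace}
Let $F$ be defined on $\A$ and equal to a linear map $L$ on $H=\{\lambda\le0\}$, where $|\lambda|=1$. Let $e$ be maximal for $L$, and suppose $|\partial_eF|_*\le|Le|_*$ almost everywhere. If $\lambda(e)=0$, or if $\lambda$ is not an extreme root, then $F=L$.
\end{lemma}
\begin{proof}
Identify $\A'$ with $\A$ by $L$. Then $L=\id$, the seminorm $|\cdot|_*$ has kernel $W$, and $\sigma_L(\alpha)$ is a positive multiple of $\alpha$. Put $E=F-\id$, $h_\alpha=\alpha F$ and $\mu=\langle e,\cdot\rangle_*$, after replacing $e$ by $-e$ if necessary so that $\lambda(e)\ge0$.

By hypothesis, $\mu E$ is non-increasing in the direction $e$. If it is constant on a segment in that direction, then so is $E$ modulo $W$, by the equality case of the Cauchy--Schwarz inequality.

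Maximality gives $\mu(t)\le|e|_*^2\|t\|$, with equality at $e$. So $\mu/|e|_*^2$ is a subgradient of $\sum w_\alpha\alpha^+$ at $e$, and hence
\begin{equation}\label{subgradient}
\mu\text{ is a non-negative combination of roots $\alpha$ with }\alpha(e)\ge0 .
\end{equation}

\head{Case I: $\lambda(e)=0$.} The maps $F(\cdot+se)-se$ are the identity on $H$, so they subconverge as $s\to+\infty$ and as $s\to-\infty$. For either limit, $\mu E$ is constant in the direction $e$, by monotonicity. The limit is therefore affine by Lemma \ref{induction}, so it is the identity. Thus $\mu E$ tends to $0$ at both ends of each line parallel to $e$. So $\mu E=0$, and Lemma \ref{induction} gives $F=\id$.

\head{Case II: $\lambda(e)>0$.} Suppose $F\ne\id$. After a translation, $H$ is the largest set $\{\lambda\le r\}$ on which $F=\id$. We have $\mu E\le0$ everywhere. By Lemma \ref{along}, the closed set $Z=\{E=0\}$ equals $\{\mu E=0\}$. Each line parallel to $e$ either lies in $Z$ or meets it in a closed ray in the direction $-e$.

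\head{Filling in the sublevel sets.} Let $\bar h_\alpha(t)$ be the infimum, over paths from $t$ to $H$, of the maximum of $h_\alpha$ on the path. Then $\bar h_\alpha\ge h_\alpha$, and
\[ \bar h_\alpha(t')\le\max\{\bar h_\alpha(t),\,h_\alpha(t)+C|t-t'|\}. \]
So $\bar h_\alpha$ is Lipschitz. It is locally constant on the open set $\{\bar h_\alpha>h_\alpha\}$, and thus takes countably many values there.

If $\alpha\ne\pm\lambda$, then $\bar h_\alpha\ge\alpha$. Indeed, a path from $t$ to $H$ in $\{h_\alpha\le r\}$ can be continued inside $H\cap\{\alpha\le r\}$ to an interior point of $H$ where $\alpha=r$. Lemma \ref{derivative} at that point gives $\alpha(t)\le r$. The same argument shows:
\begin{equation}\label{extra}
\begin{gathered}
\text{if $\lambda$ is a root and $F=\id$ on a ball of radius $r_0$ centred on $\partial H$,}\\
\text{then $\bar h_\lambda\ge\lambda$ on $\{\lambda<r_0\}$.}
\end{gathered}
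\end{equation}

\head{A degree argument.} Let $S$ be an independent set of roots of which $\mu$ is a non-negative combination. Let $O$ be an open set on which $\bar h_\alpha\ge\alpha$ for all $\alpha\in S$. Extend $S$ to a system of linear coordinates. Define $\bar F$ by replacing the coordinates $h_\alpha$ of $F$ by $\bar h_\alpha$, for $\alpha\in S$. Put
\[ Y=\{t\in O:\bar h_\alpha(t)=h_\alpha(t)\text{ for all }\alpha\in S\}. \]
On $Y$ we have $\mu E\ge0$, so $\bar F=F=\id$ there. The set $\bar F(O\setminus Y)$ lies in a countable union $\Pi$ of hyperplanes $\{\alpha=r\}$ with $\alpha\in S$. Thus a point $y\notin\Pi$ has preimage $\{y\}\cap Y$ in $O$. Also $D\bar F=\id$ almost everywhere on $Y$. For a ball $B$ with closure in $O$, it follows that
\[ \deg(\bar F,B,y)=\mathbf 1_{Y\cap B}(y)\quad\text{for almost all }y\notin\bar F(\partial B). \]
The degree is locally constant, and $Y$ is closed in $O$. We conclude:
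\begin{itemize}
\item[$(*)$] Suppose that $Y$ has positive measure in every neighbourhood of $q\in O$, and that $q\notin\bar F(\partial B)$ for some small ball $B$ centred at $q$. Then $q$ is an interior point of $Y$. The second hypothesis holds whenever $q\notin\Pi$.
\end{itemize}

\head{First use of $(*)$.} Suppose $\lambda$ is a root. It is not extreme, so it is a non-negative combination of the other roots, and hence of roots other than $\pm\lambda$. The root $-\lambda$ cannot occur in (\ref{subgradient}). So by Carath\'eodory's theorem we can choose $S$ avoiding $\pm\lambda$, and take $O=\A$. Then $Y\supset H$, and $(*)$ applies at any $q\in\partial H\setminus\Pi$. Hence (\ref{extra}) is available for some $r_0>0$. If $\lambda$ is not a root, put $r_0=\infty$.

\head{Second use of $(*)$.} Now choose $S$ among the roots with $\alpha(e)\ge0$, and take $O=\{\lambda<r_0\}$. Then $Y=Z\cap O$, because the ray from a point of $Z$ in the direction $-e$ reaches $H$ without increasing any $h_\alpha$, $\alpha\in S$.

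By maximality of $H$, the open set $O\setminus Z$ is not empty. So for a set of lines parallel to $e$ of positive measure, the ray cut out by $Z$ has its endpoint $q$ in $O$. Such a $q$ is not interior to $Y$. The endpoint depends measurably on the line, so it is approximately continuous at almost all of these lines. For such lines $Y$ has positive measure near $q$, and $(*)$ forces $q\in\Pi$.

Hyperplanes parallel to $e$ contain only a null set of lines. So a set of rays of positive measure ends on one hyperplane $\{\alpha=r\}$, with $\alpha\in S$ and $\alpha(e)>0$. Let $q$ be a density point of their endpoints in this hyperplane. Then $Y$ has density one at $q$ within $\{\alpha\le r\}$. As $\bar F$ is Lipschitz, $\bar F(t)-t=o(|t-q|)$ on that half-space. On $O\cap\{\alpha>r\}$ we have $\bar h_\alpha\ge\alpha>r$. Thus $\bar F(t)\ne q$ for all $t\ne q$ near $q$. By $(*)$, $q$ is interior to $Y$, a contradiction.
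\end{proof}

\subsection{Proof of Theorem \ref{affine}}
The directions $\lambda$ left out by Lemma \ref{halfspace} lie in an open half-space:

\begin{lemma}\label{vertex}
There are $0<\kappa<1$ and unit vectors $v_e$, $e\in\mathcal V$, such that $\alpha(v_e)<-\kappa$ for every extreme root $\alpha$ with $\alpha(e)\ne0$.
\end{lemma}
\begin{proof} See the Appendix. \end{proof}

\begin{lemma}\label{touch}
There is $\epsilon>0$ with the following property. Suppose $F$ is affine, with linear part $L$, on an open ball. Let $q$ be a boundary point of the ball in the domain of $F$, with outer unit conormal $\lambda$. Suppose that $\lambda(v_e)\ge-\kappa$ for some $e$ maximal for $L$, and that $\Lambda(DF)\le\Lambda(L)+\epsilon$ almost everywhere near $q$. Then $F$ is affine near $q$.
\end{lemma}
\begin{proof}
Take counterexamples with $\epsilon\to0$, normalized by $q=0$ and $F(q)=0$. Rescale them so that the balls converge to a half-space and the neighbourhoods of $q$ exhaust $\A$. A subsequence, with fixed $e$, converges to a map satisfying the hypotheses of Lemma \ref{halfspace}. The limit is therefore linear. So Lemma \ref{regularity} applies to the late terms, a contradiction.
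\end{proof}

\begin{proof}[Proof of Theorem \ref{affine}]
We complete the induction step. Let $\epsilon$ serve for Lemmas \ref{regularity} and \ref{touch}. Let $\Sigma$ be the relatively closed set of points near which $F$ is not affine, and suppose it is not empty. Put
\[ \Lambda_0=\inf_{t\in\Sigma}\ \lim_{\rho\to0}\ \operatorname*{ess\,sup}_{B(t,\rho)}\Lambda(DF). \]
Choose $t_0\in\Sigma$ and $R>0$ with $\Lambda(DF)<\Lambda_0+\epsilon/2$ almost everywhere on $B(t_0,4R)$. Every $t\in\Sigma\cap B(t_0,R)$ is a limit of points $t_1$ of differentiability with $\Lambda(DF(t_1))>\Lambda_0-\epsilon/2$. By Lemma \ref{regularity}, after rescaling, $F$ is affine on a small ball $B(t_1,2\rho)$.

Let $e$ be maximal for $DF(t_1)$, and consider the closed balls
\[ \overline B(t_1+sv_e,\ \rho+\kappa s),\qquad0\le s\le R. \]
Suppose one of them meets $\Sigma$. Take the first such $s$, and a point of contact $q$. The derivative of $|q-t_1-sv_e|-\kappa s$ is non-positive at this $s$, which says $\lambda(v_e)\ge-\kappa$. This contradicts Lemma \ref{touch}. Letting $t_1\to t$, we find $e\in\mathcal V$ such that the open cone $\bigcup_{0<s\le R}B(t+sv_e,\kappa s)$ misses $\Sigma$.

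For each $e$, the points of $\Sigma\cap B(t_0,R)$ with this property form a relatively closed set. One of these finitely many sets has an interior point in $\Sigma$. Near that point, $\Sigma$ lies in a Lipschitz graph over $v_e^\perp$, and $F$ is affine on each side of the graph. The two affine maps differ, since the point is in $\Sigma$. They agree on the graph, which is therefore a piece of a hyperplane. This contradicts Lemma \ref{twopieces}.
\end{proof}

\section{Random flats}\label{sec-random}
From now on $\LL$ is defined using the constant $c=c(G,G',K)$ of Lemma \ref{random}. Our aim in this section is a sublinear estimate with no exceptional set.

\begin{theorem}\label{sublinear}
For every $\epsilon>0$ there is $R_0$ such that, for every $K$-regular $\phi=(u,\tau)$, every $p\in G$ and every $R\ge R_0$, some $L\in\LL$ satisfies
\[ |\tau(q)-\tau(p)-L(\pi(q)-\pi(p))|\le\epsilon R\qquad\text{for all }q\in B(p,R). \]
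\end{theorem}

\subsection{Limits of heights}
Fix $K$-regular maps $\phi_n=(u_n,\tau_n)$ sending the identity to the identity, numbers $R_n\to\infty$, and a non-principal ultrafilter along which all limits are taken.

A \emph{random flat} is a sequence $x=(x_n)$ of random elements of $\HH$ such that $\nu_\alpha(x_{n,\alpha})/R_n$ is bounded above. The random maps $t\mapsto\tau_n(x_n,R_nt)/R_n$ then lie in a compact space of $K$-Lipschitz maps, with the topology of locally uniform convergence. They converge in law to a random map $F^x$. For countably many random flats we take the limit of the joint laws.

If $x_n-x'_n\in U_\alpha(R_nr+C)$, then almost surely
\begin{equation}\label{glue}
F^x=F^{x'}\quad\text{on }\{\alpha\ge r\}.
\end{equation}
We say that $x$ is \emph{generic below $r$ in $\gamma$} if $x_{n,\gamma}=y_n+z_n$, where $z_n$ is uniform in $U_\gamma(R_nr)$ and is independent of the collection formed by $y_n$ and the other coordinates of $x_n$.

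\begin{lemma}\label{random}
There is $c=c(G,G',K)>0$ with the following property. If $x$ is generic below $r$ in $\gamma$, then almost surely $F^x$ satisfies the barrier condition for $\gamma$ on $\{\gamma<r\}$.

Suppose also that $x_n-x'_n\in U_\alpha(R_nr'+C)$, where $\alpha\ne\gamma$, and that $z_n$ remains independent when $x'_{n,\alpha}$ is added to the collection. Then the condition holds for the map $F^x\cup F^{x'}$ on two copies of $\{\gamma<r\}$ glued along $\{\alpha\ge r'\}$.
\end{lemma}
\begin{proof}
In either setting, suppose that some $F$ in the support of the limit law violates the condition at $(t,\delta)$. Then $\gamma(t)+\delta<r$. For each $\beta$ there is a polygonal path $\zeta_\beta$ from $t$ to $\{\gamma\ge\gamma(t)+\delta\}$ on which $\beta F<\beta F(t)+c\delta$. Along the ultrafilter, the $n$-th rescaled map is within $c\delta$ of $F$ on all these paths with probability at least some $p_0>0$.

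Cover $U_\gamma(R_nr)$ by lattice translates of $U_\gamma(R_n(\gamma(t)+\delta))$. Those that are needed lie in $3U_\gamma(R_nr)$. So we can fix all variables except $z_n$, and one translate $U$, in such a way that this event occupies a proportion at least $p_0/C$ of $U$.

Take two values of $z_n$ in $U$ for which the event occurs. Follow $R_n\zeta_\beta$ using the first value, change to the second value at the end, and return. The change costs bounded length, as does each passage between $x_n$ and $x'_n$. We obtain a path of length $O(R_n)$ on which
\[ \beta\tau_n\le R_n(\beta F(t)+2c\delta)+C. \]
Apply Lemma \ref{path} for every $\beta$, and then (\ref{distance}). As $z_n$ ranges over the event in $U$, the image of the point over $R_nt$ stays in a ball of radius $Cc\delta R_n+o(R_n)$. Lemma \ref{count} gives
\[ p_0/C\le\exp\big(Cc\delta R_n-\delta R_n/C+o(R_n)\big), \]
which is false if $c$ is small.
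\end{proof}

For $r=(r_\alpha)\in\R_{>0}^\triangle$ put
\[ X_n(r)=\prod_\alpha U_\alpha(R_nr_\alpha),\qquad P(r)=\{t:\alpha(t)<r_\alpha\text{ for all }\alpha\}. \]
Suppose $x$ is generic below $r_\alpha$ in every $\alpha$. By Theorem \ref{affine}, $F^x$ is then almost surely affine on $P(r)$, with linear part in $\LL$.

\subsection{Shrinking a box}
If $r'_\alpha<r_\alpha$ and the other entries agree, then $X_n(r')$ is an exponentially small part of $X_n(r)$. The next lemma shows that it nevertheless gives the same affine map.

\begin{lemma}\label{shrink}
There is $\delta=\delta(G,G',K)>0$ with the following property. Let $r,r'\in[1-\delta,1]^\triangle$ agree except possibly at $\alpha$. Let $x_n$ be uniform in $X_n(r)$, and obtain $x'_n$ by resampling its coordinate $\alpha$ uniformly in $U_\alpha(R_nr'_\alpha)$. Then almost surely $F^x|_{P(r)}$ and $F^{x'}|_{P(r')}$ are restrictions of the same affine map.
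\end{lemma}
\begin{proof}
Choose $\eta>0$ with $\gamma(n_\alpha)\le1-3\eta$ for all $\gamma\ne\alpha$. We take $\delta$ much smaller than $\eta$. Let $D_0$ be the closed ball of radius $\eta$ in $\ker\alpha$. Let $Y$ be the tripod made of two copies of $[1-2\delta,1+2\delta]$ glued along $[1,1+2\delta]$, with coordinate $s:Y\to\R$.

Evaluating $F^x$ or $F^{x'}$ at $t(y,w)=s(y)n_\alpha+w$ defines a map $F:Y\times D_0\to\A'$, by (\ref{glue}). All these points satisfy $\gamma<r_\gamma$ for $\gamma\ne\alpha$. So $F$ satisfies the barrier condition for each $\gamma\ne\pm\alpha$, by Lemma \ref{random}. Recall that these roots span $\A^*$.

\head{Step 1.} \emph{$F(y,w)=E(y)+Tw$, where $T$ is the restriction to $\ker\alpha$ of an element of $\LL$.}

For rational $s$, add to $x_n$ an independent uniform element of $U_\alpha(R_ns)$. The resulting limit map is affine on a polytope whose closure contains $sn_\alpha+D_0$, and it agrees with $F^x$ on this disc by (\ref{glue}). Do the same for $x'$. By continuity, $F(y,w)=E(y)+T_yw$, where $E$ and $T_y$ are Lipschitz in $y$ and each $T_y$ is a restriction of an element of $\LL$.

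Let $E$ and $T_y$ be differentiable at an interior point $y$ of a leg. As in Lemma \ref{derivative}, for each interior point $w$ of $D_0$ there are $\beta_\gamma\in\triangle'$ with $\beta_\gamma DF(y,w)\in\R_{>0}\gamma$, for $\gamma\ne\pm\alpha$. These $\beta_\gamma$ span $(\A')^*$. One choice of them serves for a set of $w$ of positive measure. On that set the multiple of $\gamma$ is determined by $\beta_\gamma T_y$, so $\beta_\gamma(E'(y)+T'_yw)$ is constant there. Hence $T'_y=0$, and $T_y$ is constant.

\head{Step 2.} \emph{If $|w|,|w'|\le\eta/2$ and $F(y,w)=F(y',w')$, then $t(y,w)=t(y',w')$.}

Let $\gamma\ne\pm\alpha$, and let $\beta$ be given by the barrier condition at $(y,w)$ for a sequence of scales tending to $0$. Paths in $\{y\}\times D_0$ show that $|\beta T|\ge1/C$. From both points, move a distance $\eta/2$ in the direction in which $\beta T$ decreases fastest. This lowers $\beta F$ by at least $\eta/C$. The new points can be joined by a path on which $\beta F$ varies by at most $C\delta$.

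For small $\delta$ we have therefore joined $(y,w)$ to $(y',w')$ within $\{\beta F\le\beta F(y,w)\}$. So $\gamma(t(y',w'))\le\gamma(t(y,w))$. By symmetry equality holds, and these $\gamma$ span.

\head{Step 3.} Let $\xi(y)$ be the class of $E(y)$ in the line $\A'/T(\ker\alpha)$. If $\xi(y)=\xi(y')$, then $F(y,0)=F(y',w')$ with $|w'|\le C\delta$. Step 2 gives $s(y)=s(y')$ and $E(y)=E(y')$. As $Y$ is compact, $s=\psi\circ\xi$ for a continuous function $\psi$ on the interval $\xi(Y)$.

The tripod without its three ends is connected and dense. So each interior point of $\xi(Y)$ is the image of a point $y$ that is not an end. Near $y$, the function $s$ takes values both larger and smaller than $s(y)$. Hence $\psi$ has no interior local extremum, and is therefore injective.

It follows that $E(y)$ depends only on $s(y)$. Thus $F^x=F^{x'}$ at the points $sn_\alpha+w$ with $1-2\delta<s<1-\delta$ and $w\in D_0$. These points contain an open subset of $P(r)\cap P(r')$.
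\end{proof}

\subsection{Proof of Theorem \ref{sublinear}}
\begin{proof}
Take counterexamples $\phi_n$, with $R_n\to\infty$ and $\epsilon$ fixed. After left translations, $p$ and $\phi_n(p)$ are the identity elements.

Resample the coordinates one at a time. By Lemma \ref{shrink}, independent uniform samples from $X_n(r)$ and $X_n(r')$ almost surely give the same affine map, for any $r,r'\in[1-\delta,1]^\triangle$. So this map is not random, and does not depend on $r$ in this range. Replacing $R_n$ by $\rho R_n$ gives the same conclusion on $[(1-\delta)\rho,\rho]^\triangle$, for every $\rho>0$. These ranges overlap, so a single affine map serves for all of them. Its value at $0$ is at most $C\rho$ for every $\rho$. It is therefore a linear map $L\in\LL$.

Choose points $q_n=(y_n,R_nt_n)$ at which the asserted inequality fails for this $L$. Moving them by $o(R_n)$, we may assume that $t_n=t$ is constant and that $b=\lim\tau_n(q_n)/R_n\ne Lt$.

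Apply the preceding discussion to the recentred maps $\phi_n(q_n)^{-1}\phi_n(q_n\,\cdot)$ and the sets $X_n(\rho,\dots,\rho)$. The resulting affine map vanishes at $0$. In the original coordinates this says that $F^x(t)=b$ when $x_n$ is uniform in $y_n+X_n(r)$, where $r_\alpha=\rho+\alpha(t)$.

For large $\rho$, this $r$ lies in one of the ranges above. Also $\nu_\alpha(y_{n,\alpha})\le CR_n$, so the uniform measures on $y_n+X_n(r)$ and $X_n(r)$ differ by $o(1)$ in total variation. Since $t\in P(r)$, we get $F^x(t)=Lt$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{global}}\label{sec-global}

\subsection{From sublinear to bounded error}\label{sec-bounded}
\begin{proof}[Proof of Theorem \ref{global}(i)]
We may assume that $\phi$ sends the identity to the identity. The linear maps given by Theorem \ref{sublinear} at $(p,R)$ and $(p',R')$ differ by at most $C\epsilon$ when $d(p,p')\le1$ and $R\le R'\le2R$. For small $\epsilon$ they therefore all have the same type $\sigma$. Put $h_\alpha=\sigma(\alpha)\tau$. Then, uniformly in $\phi,x,t$,
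\begin{equation}\label{descent}
h_\alpha(x,t-z)\le h_\alpha(x,t)-c\,\alpha(z)+o(|z|)+C\qquad\text{when }\alpha(z)\ge0 .
\end{equation}

\head{Boundary maps.} Let $\beta=\sigma(\alpha)$ and $\alpha(z)>0$. By (\ref{descent}) and Lemma \ref{path}, the increments of $u_\beta(x,t-sz)$ over unit intervals of $s$ decay geometrically. So there is a limit as $s\to\infty$.

The limit is independent of $t$ and $z$, because two such rays are joined at time $s$ by a segment of length $O(s)$ on which $h_\alpha$ tends to $-\infty$ linearly in $s$. It is independent of $x_\gamma$ for $\gamma\ne\alpha$, because we may choose $z$ with $\gamma(z)<0$, and then the two flats approach each other along the ray. Call the limit $g_\beta(x_\alpha)$. Taking $z=n_\alpha$ gives
\begin{equation}\label{boundary}
\nu_\beta\big(u_\beta(x,t)-g_\beta(x_\alpha)\big)\le h_\alpha(x,t)+C .
\end{equation}

\head{The boundary map determines the height.} For a large constant $M$ put
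\[ m_\alpha(v,r)=\sup\{\nu_\beta(g_\beta(v')-g_\beta(v)):v'\in v+U_\alpha(r+M)\}. \]
We claim that
\begin{equation}\label{height}
h_\alpha(x,t)=m_\alpha(x_\alpha,\alpha(t))+O(1).
\end{equation}
Let $x'\in x+U_\alpha(\alpha(t)+M)$. The points $(x,t)$ and $(x',t)$ are within $CM$ of each other. So (\ref{boundary}) gives $m_\alpha\le h_\alpha+CM$.

Suppose $m_\alpha(x_\alpha,\alpha(t))\le h_\alpha(x,t)$. Let $L$ be given by Theorem \ref{sublinear} on a ball of radius $CM$ about $(x,t)$. Then $\tau(x',t)=\tau(x,t)+o(M)$. We check that for every $\beta'\in\triangle'$,
\[ \nu_{\beta'}\big(u_{\beta'}(x',t)-u_{\beta'}(x,t)\big)\le\beta'\tau(x,t)+o(M). \]
For $\beta'=\beta$ this follows from (\ref{boundary}) and our supposition. For $\beta'\ne\beta$, the functional $\beta'L$ is non-zero and is not a positive multiple of $\alpha$. So there is $z$ with $\alpha(z)=1$ and $\beta'Lz<0$. By compactness of $\LL$ we can take $|z|$ bounded independently of $L$. Now apply Lemma \ref{path} to the path that changes $x$ to $x'$ over $t+Mz$.

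All the points $\phi(x',t)$ thus lie in a ball of radius $o(M)$. For large $M$ this contradicts Lemma \ref{count}, and (\ref{height}) follows.

\head{The height is affine.} By (\ref{circuit}), $h_\alpha=\sum_{\gamma\in S_\alpha}b'_\gamma h_\gamma$. By (\ref{height}), the right side is independent of $x_\alpha$ up to bounded error. So $h_\alpha(x,t)=f_\alpha(\alpha(t))+O(1)$, where $f_\alpha(s)=h_\alpha(0,sn_\alpha)$. It follows that for all real $s_\gamma$,
\[ f_\alpha\Big(\sum b_\gamma s_\gamma\Big)=\sum b'_\gamma f_\gamma(s_\gamma)+O(1). \]
As $S_\alpha$ has at least two elements, $f_\alpha(s+s')=f_\alpha(s)+f_\alpha(s')+O(1)$. So $\lim2^{-n}f_\alpha(2^ns)$ exists, is a linear function $a_\alpha s$, and is at bounded distance from $f_\alpha$. By (\ref{descent}), $a_\alpha\ge c$. Since the $\sigma(\alpha)$ span, $\tau(x,t)=Lt+O(1)$ for a linear map $L$ with $\sigma(\alpha)L=a_\alpha\alpha$.

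If $\beta\notin\sigma(\triangle)$, repeat the construction of the boundary map using vectors $z$ with $\beta Lz>0$. For every root $\gamma$ there is such a $z$ with $\gamma(z)<0$, so the limit $g_\beta$ is a constant. The analogue of (\ref{boundary}) holds. By (\ref{distance}), $\phi$ is at bounded distance from the standard map $g\times L$. All bounds depend only on $G,G',K$.

\head{Coarse embeddings.} If $\phi$ is a coarse embedding, then so is $g\times L$. Let $v,v'\in V_\alpha$ and $\beta=\sigma(\alpha)$. The points $(v,t),(v',t)$ are boundedly close exactly when $\alpha(t)\ge\nu_\alpha(v-v')-O(1)$. Their images are boundedly close exactly when $a_\alpha\alpha(t)\ge\nu_\beta(g_\beta(v)-g_\beta(v'))-O(1)$. Hence
\[ \nu_\beta\big(g_\beta(v)-g_\beta(v')\big)=a_\alpha\nu_\alpha(v-v')+O(1), \]
with the bound now depending on $\phi$. By (\ref{distance}), $g\times L$ is a quasi-isometric embedding.
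\end{proof}

\subsection{Realizing a bend}
We use two classical facts. A symmetric function $d\ge0$ that vanishes exactly on the diagonal and satisfies $d(x,z)\le2\max\{d(x,y),d(y,z)\}$ is comparable to a metric \cite{Fr}. The square root of a doubling metric admits a bi-Lipschitz embedding in some $\R^N$ \cite{As}.

Let $f:\R\to\R$ be increasing and bi-Lipschitz. By (\ref{sum}), for small $\epsilon$ the first fact applies to $\exp(2\epsilon f(\nu_\gamma(y-y')))$ on $V_\gamma$. The resulting metric is doubling, since $U_\gamma(r+C)$ is covered by boundedly many translates of $U_\gamma(r)$. So there is $g_f:V_\gamma\to\R^N$ with
\[ \epsilon^{-1}\log|g_f(y)-g_f(y')|=f(\nu_\gamma(y-y'))+O(1). \]

\begin{proof}[Proof of Theorem \ref{global}(ii)]
Let $L't=L(t+\alpha(t)v)$ be a bend. Put $F=L$ on $\{\alpha\ge0\}$ and $F=L'$ on $\{\alpha\le0\}$. This map is bi-Lipschitz and is at infinite distance from every affine map.

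For $\gamma\in\triangle$ let $\beta=\sigma_L(\gamma)$ and $\beta'=\sigma_{L'}(\gamma)$, with $\beta L=a\gamma$ and $\beta'L'=a'\gamma$. Then
\[ \frac{\beta F(t)}{a}=\gamma(t)+\min\{\alpha(t),0\}\gamma(v),\qquad
\frac{\beta'F(t)}{a'}=\gamma(t)-\frac{\max\{\alpha(t),0\}\gamma(v)}{1+\alpha(v)} . \]
If $\gamma\ne\pm\alpha$, then $\gamma(v)\le0$, so the smaller of these two numbers is $\gamma(t)$. Assign to $\gamma$ the two pairs $(\beta,\ r\mapsto ar)$ and $(\beta',\ r\mapsto a'r)$. If $\gamma=\pm\alpha$, then $\beta F=f\circ\gamma$ for an increasing bi-Lipschitz $f$, and we assign to $\gamma$ the pair $(\beta,f)$. In both cases, summing over the pairs $(\beta,f)$ assigned to $\gamma$,
\begin{equation}\label{compare}
\sum\big(f(r)-\beta F(t)\big)^+\asymp\big(r-\gamma(t)\big)^+ .
\end{equation}

Fix $\epsilon$ and $N$ that serve for all these pairs. Let $G''$ have roots $\triangle'$, with each root space a sum of sufficiently many copies of $\R^N$, and with $J_\beta=\epsilon\cdot\id$. Then $\nu_\beta=\epsilon^{-1}\log|\cdot|+O(1)$. For each pair $(\beta,f)$ assigned to $\gamma$, place $g_f(x_\gamma)$ in a separate summand of the root space of $\beta$. This defines $g(x)$. By (\ref{distance}) and (\ref{compare}), the map $(x,t)\mapsto(g(x),F(t))$ is a quasi-isometric embedding. It is at infinite distance from every standard map, because of $F$.
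\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{vertex}]
Fix $e\in\mathcal V$. The norm $\|\cdot\|$ is linear near $e$ on the common kernel of the roots vanishing at $e$. As $e$ is a vertex, this common kernel is $\R e$.

Suppose there is no vector at which all extreme roots with $\alpha(e)\ne0$ are negative. Then there is a non-trivial relation $\sum a_\alpha\alpha=0$, with $a_\alpha\ge0$, supported on these roots. Scale it so that $a_\alpha\le w_\alpha$ for all $\alpha$, with equality on a non-empty set $S$. In the relation $\sum(w_\gamma-a_\gamma)\gamma=0$, the coefficients vanish on $S$ and are positive outside $S$.

For $\alpha\in S$, take $v$ at which $\alpha$ is the only positive root. Evaluating the last relation at $v$ shows that every root outside $S$ vanishes at $v$. This includes all roots vanishing at $e$, so $v\in\R e$. Consequently all roots outside $S$ vanish at $e$, and each member of $S$ is the only root positive at $e$ or at $-e$. So $|S|\le2$, and the relation $\sum a_\alpha\alpha=0$ is supported on $S$. Hence $S=\{\alpha,-\alpha\}$ and $G$ has a rank one factor, a contradiction.

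This gives $v_e$. The number $\kappa$ exists because $\mathcal V$ and $\triangle$ are finite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cases}]
In case (a) there is no extreme root, so there is no bend. In the other cases, suppose $L'=LM$ is a bend, with $Mt=t+\alpha(t)v$. As $G$ has no rank one factor, $\gamma(v)\ne0$ for some root $\gamma\ne\pm\alpha$.

In case (b), both $L$ and $L'$ induce bijections between the root kernels, so $M$ permutes the root kernels of $G$. But $\gamma M^n=\gamma+a_n\gamma(v)\alpha$ with $a_n$ strictly increasing. These functionals have infinitely many different kernels, a contradiction.

In case (c), the functionals $\alpha$, $\gamma$ and $\gamma M^{-1}$ are pairwise non-parallel and linearly dependent. They are positive multiples of $\sigma_L(\alpha)L$, $\sigma_L(\gamma)L$ and $\sigma_{L'}(\gamma)L$ respectively. This contradicts the hypothesis on $G'$.
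\end{proof}

\end{document}
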